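\documentclass[a4paper]{amsart}
\usepackage[hmargin=30mm,vmargin=25mm]{geometry}
\usepackage{amssymb,mathtools,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\newcommand{\W}{\mathcal{W}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\YY}{\mathbf{Y}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\order}{\sqsubset}

\title{Strict monotonicity of cogrowth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a finitely generated acylindrically hyperbolic group with any word metric, let $N$ be an infinite normal subgroup, and let $H$ be a subgroup of $N$. We prove that $H$ and $N$ have the same growth rate if and only if $N$ preserves a mean on $G/H$. In particular, nested normal subgroups have the same growth rate exactly when their quotient is amenable. The same holds for proper actions with a strongly contracting element, provided the growth rate $\delta_N$ exceeds the complementary growth. For these actions we also prove that if $G/N$ is non-amenable then $N$ has $O(r^{-3/2}\exp(\delta_Nr))$ elements of norm at most $r$.
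\end{abstract}

\maketitle

\section{Introduction}

A proper action of a group $G$ on a geodesic metric space $X$ assigns to each subgroup $H$ the exponential \emph{growth rate} $\delta_H$ of its orbit. Passing to a smaller subgroup cannot increase this number. The basic problem of cogrowth is to decide when it decreases.

For normal subgroups of a free group acting on its Cayley tree the answer is classical. Grigorchuk's formula \cite{Gri} converts $\delta_N$ into the spectral radius of the simple random walk on $G/N$, and Kesten \cite{Kes} proved that a quotient map preserves the spectral radius exactly when its kernel is amenable. Hence, normal subgroups $N'\leqslant N$ have equal growth rates if and only if $N/N'$ is amenable. For general groups and metrics no such formula is available. We show that the conclusion holds nonetheless, and extends to subgroups that are not normal.

\begin{theorem}\label{main}
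Let $G$ act properly by isometries on a geodesic metric space $X$, and let $N$ be an infinite normal subgroup of $G$. Assume one of the following.
\begin{enumerate}
\item[\textup{(A)}] $G$ is acylindrically hyperbolic and the action is cobounded.
\item[\textup{(C)}] $G$ is not virtually cyclic and has a strongly contracting element, and $\delta_N$ is finite and greater than the complementary growth of the action.
\end{enumerate}
Then a subgroup $H\leqslant N$ satisfies $\delta_H=\delta_N$ if and only if $N$ preserves a mean on $G/H$.

Moreover, if $\mathcal H$ is a family of subgroups of $N$ such that $N$ preserves no mean on $\bigsqcup_{H\in\mathcal H}G/H$, then $\sup_{H\in\mathcal H}\delta_H<\delta_N$.
\end{theorem}

Definitions are in Section~\ref{sec:prelim}. Hypothesis (A) covers every locally finite Cayley graph of an acylindrically hyperbolic group, whether or not it has strongly contracting elements. Hypothesis (C) allows cusps, as long as the excursions into them grow more slowly than $N$. The condition on means is a form of relative co-amenability, see \cite{CM}. If $H$ is normal in $G$ it says that $N/H$ is amenable. If $N=G$ it says that $H$ is co-amenable in $G$.

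Beyond the settings that have an exact formula, previous work concerns the two ends of the range of growth rates of normal subgroups. At the lower end, Arzhantseva and Cashen \cite{AC} proved $\delta_N>\delta_G/2$ for actions with a strongly contracting element and purely exponential growth. Coulon \cite{Cou} and Yang \cite{Yan22} extended this to divergent actions, and Ding and Yang \cite{DY1,DY2} to word metrics on acylindrically hyperbolic groups. At the upper end, the criterion of Grigorchuk \cite{Gri}, Cohen \cite{Coh}, and Brooks \cite{Bro} for $\delta_H=\delta_G$ was extended to hyperbolic groups by Coulon, Dal'Bo, and Sambusetti \cite{CDS}, and to strongly positively recurrent actions on hyperbolic spaces by Coulon, Dougall, Schapira, and Tapie \cite{CDST}. For actions with a strongly contracting element, Coulon \cite{Cou} showed that $\delta_N=\delta_G$ when $G/N$ is amenable. A criterion for non-hyperbolic spaces is asked for at the end of \cite{AC}; see also \cite[Section~7.1]{CDST}.

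The case $N=G$ of Theorem~\ref{main} is such a criterion, and the proof for $H=1$ gives back $\delta_N>\delta_G/2$. The main content of the theorem lies between these ends. When $\delta_N<\delta_G$ the strict inequality appears to be new even for word metrics on hyperbolic groups and for closed manifolds of variable negative curvature.

\begin{corollary}\label{cor:normal}
For the following actions, normal subgroups $N'\leqslant N$ of $G$ satisfy $\delta_{N'}=\delta_N$ if and only if $N/N'$ is amenable.
\begin{enumerate}
\item $G$ is a non-elementary hyperbolic group, the mapping class group of a closed orientable surface of genus at least two, or $\mathrm{Out}(F_n)$ with $n\geqslant2$, and $X$ is any locally finite Cayley graph of $G$.
\item $G$ is acylindrically hyperbolic and is the fundamental group of a closed manifold, and $X$ is the universal cover, for any Riemannian metric on the manifold.
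\item $G$ is not virtually cyclic and acts properly and cocompactly, with a rank one isometry, on a CAT(0) space $X$.
\item $G$ is a lattice, uniform or not, in the isometry group of $X=\mathbb H^n$.
\end{enumerate}
\end{corollary}

\begin{corollary}\label{cor:teich}
Let the mapping class group $G$ of a closed orientable surface of genus $g\geqslant2$ act on Teichm\"uller space. Then $\delta_H=6g-6$ if and only if $H$ is co-amenable in $G$. There is $\epsilon>0$ such that $\delta_H\leqslant 6g-6-\epsilon$ whenever all infinite order elements of $H$ are pseudo-Anosov, and hence for all convex cocompact $H$.
\end{corollary}

The theorem of \cite{CDST} cannot simply be applied to $N$. If the action has a strongly contracting element and $\delta_N<\delta_G$, then the Poincar\'e series of $N$ converges at $\delta_N$ \cite{Cou,Yan22}, so $N$ is not strongly positively recurrent. This convergence answered \cite[Question~4.2]{AC}. Our second theorem gives its sharp quantitative form.

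\begin{theorem}\label{second}
Assume \textup{(C)}. If $G/N$ is non-amenable then there is a constant $C$ such that for all $r\geqslant1$:
\[\#\{g\in N\mid d(o,g.o)\leqslant r\}\leqslant Cr^{-3/2}\exp(\delta_Nr).\]
\end{theorem}

The exponent $3/2$ is the one found in the local limit theorem for hyperbolic groups \cite{Gou} and in \cite[Conjecture~1.1]{Tan}. It cannot be increased: by Grigorchuk's formula and the local limit theorem on a tree, it is attained by the kernel of the map $F_3\to F_2$ that kills one generator.

The proof of the strict inequality in Theorem~\ref{main} uses neither a boundary nor a coding. As in \cite{CDST}, we regard the function $K_s(g):=\exp(-sd(o,g.o))$ as a convolution operator. There are four steps.
\begin{enumerate}
\item On $\ell^2(G/N)$, where $N$ acts trivially, $K_s$ has norm $O(1/(s-\delta_N))$.
\item Fix $t\in N$, of norm $|t|$. Copies of the set of elements in which $t$ does not occur can be joined by $t$ with few collisions. It follows that $t$ occurs along a typical geodesic with frequency at least about $\exp(-\delta_N|t|)$.
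\item This frequency cancels the weight of $t$. So, the derivative of $K_s$ is essentially dominated by $K_s*\one_t*K_s$, with a loss that hardly depends on $t$. We average over $t$, using a measure on $N$ that has very small norm on $\ell^2(G/H)$.
\item Thus, $K_s$ has norm $o(1/(s-\delta_N))$ on $\ell^2(G/H)$. This is too small for $K_s$ to be singular at $\delta_N$.
\end{enumerate}
Step (2) is a quantitative version, for operators, of the free product argument of \cite{DPPS,ACT,AC}. In case (A) there is a further obstacle. Occurrences of $t$ are detected by projections, and a geodesic of $X$ need not pass anywhere near them. We surround $t$ by long markers, and show that avoiding a marker is exponentially more expensive than inserting one.

Two examples delimit Theorem~\ref{main}. First, with its standard generators $F_2\times F_2$ has the same growth rate as its factors, so some hyperbolicity is necessary. Second, the condition on means cannot be replaced by co-amenability of $H$ in $N$. In the spirit of \cite{MP}, map $G=F_3$ onto $F_2\wr\mathbb Z$, let $N$ be the preimage of the base group, and let $H\lhd N$ be the kernel of one coordinate. Every finite subset of $N$ fixes a point of $G/H$, so $\delta_H=\delta_N$, although $N/H\cong F_2$.

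\section{Preliminaries}\label{sec:prelim}

Throughout, $G$, $X$, and $N$ are as in Theorem~\ref{main}, and $o\in X$ is a basepoint. Put $|g|:=d(o,g.o)$ and $d(g,g'):=|g^{-1}g'|$. Properness means that $\{g\mid |g|\leqslant r\}$ is finite for every $r$. The value of an unnumbered constant $C$ may change from line to line.

\subsection{Growth}
For $A\subset G$ let $\delta_A:=\limsup_{r\to\infty}\frac1r\log\#\{g\in A\mid |g|\leqslant r\}$. For a non-negative function $\phi$ on $G$ write $\phi(A):=\sum_{g\in A}\phi(g)$. Juxtaposition of functions denotes the pointwise product, $*$ denotes convolution, and $\one_A$ is the indicator of $A$. With $K_s(g):=\exp(-s|g|)$, the Poincar\'e series of $A$ is $K_s(A)$. We abbreviate $\delta:=\delta_N$. In both cases $\delta$ is finite, and it is positive because $N$ contains a non-abelian free group.

Let $\mathcal O_R$ be the set of $g\in G$ for which some geodesic, possibly degenerate, joins the closed $R$--balls about $o$ and $g.o$ and has interior disjoint from the closed $R$--neighborhood of $G.o$. The \emph{complementary growth} \cite{ACT} is $\inf_R\delta_{\mathcal O_R}$. In case (C) fix $R$ with $\delta_{\mathcal O_R}<\delta$. In case (A) fix $R$ such that $G.o$ is $R$--dense. Let $\CC:=\{g\mid|g|\leqslant4R+1\}\cdot\mathcal O_R$. This set contains $1$ and is finite in case (A). In both cases there is $\beta_0>0$ such that:
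\begin{equation}\label{eq:tail}
K_{\delta-2\beta_0}(\CC)<\infty.
\end{equation}

For each $w\in G$ fix a geodesic $\gamma\colon[0,|w|]\to X$ from $o$ to $w.o$. Set $r_0:=0$. Let $r_i$ be the first time $r\geqslant r_{i-1}+2R+1$ at which $\gamma$ is within $R$ of $G.o$, or $r_i:=|w|$ if there is no such time. Stop at the first $n=n(w)\geqslant1$ with $r_n=|w|$. Choose $w_i\in G$ with $d(w_i.o,\gamma(r_i))\leqslant R$, taking $w_0=1$ and $w_n=w$. We call $w_0,\dots,w_n$ the \emph{chain} of $w$, and $u_i:=w_{i-1}^{-1}w_i$ its \emph{steps}.

Each step lies in $\CC$, as one sees by splitting it at the last time $r\leqslant r_{i-1}+2R+1$ at which $\gamma$ is within $R$ of $G.o$. The vertices $w_0,\dots,w_{n-1}$ are distinct, $n\leqslant|w|+1$, and $d(w_a,w_b)$ differs from $|r_b-r_a|$ by at most $2R$. Cutting the chain at $j$ vertices factors $w$ into pieces whose norms sum to at most $|w|+2Rj$.

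\subsection{Operator norms}
For a $G$--set $\Omega$ and $\phi\geqslant0$, let $\|\phi\|_\Omega\in[0,\infty]$ be the norm of $\sum_g\phi(g)g$ on $\ell^2(\Omega)$. It is monotone, subadditive, submultiplicative under convolution, and continuous along increasing sequences. We write $\|\phi\|:=\|\phi\|_{G/N}$. For $H\leqslant N$:
\begin{equation}\label{eq:norms}
\phi(H)\leqslant\|\phi\|_{G/H}\leqslant\|\phi\|\leqslant\phi(G).
\end{equation}
The middle inequality follows by taking $\ell^2$ norms along the fibers of $G/H\to G/N$. If $\phi(g)=\phi(g^{-1})$ for all $g$, then Kesten's formula, applied to finitely supported truncations, gives:
\begin{equation}\label{eq:kesten}
\|\phi\|\leqslant\limsup_{j\to\infty}\phi^{*j}(N)^{1/j}.
\end{equation}
We also use the standard fact that a group preserving no mean on $\Omega$ carries a finitely supported symmetric probability measure $\nu_0$ with $\|\nu_0\|_\Omega<1$.

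\begin{lemma}\label{resolvent}
There is $C_0$ such that for each $\beta\in(0,\beta_0]$ there is $W_\beta\geqslant0$ with $W_\beta(G)\leqslant C_0\beta$ and, for all $s\in[\delta,\delta+1]$:
\[K_{s-\beta}\leqslant\sum_{j\geqslant0}K_s*(W_\beta*K_s)^{*j}.\]
\end{lemma}
\begin{proof}
If $w$ has steps $u_1,\dots,u_n$ then:
\[\exp(\beta|w|)\leqslant\prod_{i=1}^n\exp(\beta|u_i|)=\sum_{I\subset\{1,\dots,n\}}\prod_{i\in I}\big(\exp(\beta|u_i|)-1\big).\]
A set $I=\{i_1<\dots<i_j\}$ gives a factorization $w=g_0u_{i_1}g_1\cdots u_{i_j}g_j$ of total norm at most $|w|+4Rj$, and distinct sets give distinct factorizations. So we may take
$W_\beta(u):=\exp(4R(\delta+1))\big(\exp(\beta|u|)-1\big)K_\delta(u)\one_\CC(u)$.
The bound on $W_\beta(G)$ follows from \eqref{eq:tail}.
\end{proof}

\subsection{Contraction and projections}
A subset $Y\subset X$ is \emph{strongly contracting} if there is $C'$ such that the closest point projection to $Y$ of any geodesic avoiding the open $C'$--neighborhood of $Y$ has diameter at most $C'$. An infinite order element $c$ is strongly contracting if $\langle c\rangle.o$ is. A group is \emph{acylindrically hyperbolic} if it has a non-elementary acylindrical action on a hyperbolic space \cite{Osi}. That space need not be $X$.

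In case (A) fix such an action and a loxodromic element $c\in N$ \cite[Lemma~7.1]{Osi}. In case (C) fix a strongly contracting element $c\in N$ \cite[proof of Theorem~1.1]{AC}. Let $E$ be the maximal virtually cyclic subgroup containing $c$. The same references show $N\not\subset E$, so fix $h\in N-E$.

Identify $\YY:=G/E$ with the set of translates of an $E$--orbit, in the hyperbolic space in case (A) and in $X$ in case (C). Closest point projections between these translates satisfy the axioms of Bestvina, Bromberg, and Fujiwara \cite{BBF}. See \cite[proofs of Theorems~4.42 and~6.8]{DGO} for case (A), and \cite{ACT} for case (C). We use the refinement due to Bestvina, Bromberg, Fujiwara, and Sisto.

\begin{theorem}[{\cite[Theorem~4.1, Lemma~2.2, Proposition~2.3]{BBFS}}]\label{BBFS}
There is a $G$--invariant family of symmetric functions $d_\Y\colon(\YY-\{\Y\})^2\to[0,\infty)$ satisfying the triangle inequality, such that $d_\Y(\X,\Z)$ differs by a bounded amount from the diameter of the projection of $\X\cup\Z$ to $\Y$, and for every sufficiently large $\theta$:
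\begin{enumerate}[label=\textup{(P\arabic*)}]
\item\label{P1} If $d_\Y(\X,\Z)>\theta$ then $d_\Z(\X,\W)=d_\Z(\Y,\W)$ for all $\W\neq\Z$.
\item\label{P2} $d_\Y(\X,\X)\leqslant\theta$.
\item\label{P3} The set $\YY[\X,\Z]:=\{\X,\Z\}\cup\{\Y\mid d_\Y(\X,\Z)>2\theta\}$ is finite. It has a total order $\order$, running from $\X$ to $\Z$, such that $\Y_0\order\Y_1\order\Y_2$ implies $d_{\Y_1}(\Y_0,\Y_2)=d_{\Y_1}(\X,\Z)$. For distinct interior elements, $\Y_0\order\Y_1$ if and only if $d_{\Y_0}(\X,\Y_1)>\theta$.
\end{enumerate}
\end{theorem}

In case (C) take $\theta$ so large that $d_\Y(xE,yE)>2\theta$ forces every geodesic from $x.o$ to $y.o$ to enter the $C'$--neighborhood of $\Y$. Since $c$ translates along its axis, we may replace it by a power and assume:
\begin{equation}\label{eq:spin}
d_E(\X,c^i\X)>4\theta\quad\text{for all }\X\neq E\text{ and }i\neq0.
\end{equation}
By \ref{P2}, no non-trivial power of $c$ fixes $hE$, so $E\cap hEh^{-1}$ is finite.

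\section{Gates}

The next proposition contains all the geometry we need. We call the elements of $P(x,y)$ the \emph{gates} between $x$ and $y$. Properties \ref{G4} and \ref{G5} are forms of Yang's extension lemma \cite{Yan19}.

\begin{proposition}\label{gates}
There are an integer $D\geqslant1$, a set $F\subset N$ of at most $8$ elements, each of norm at most $D$, and finite totally ordered sets $P(x,y)\subset G$, for $x,y\in G$, with the following properties.
\begin{enumerate}[label=\textup{(G\arabic*)}]
\item\label{G1} As sets, $P(gx,gy)=gP(x,y)$, $P(x,y)=P(y,x)$, and $P(x,x)=\emptyset$.
\item\label{G2} For all $x,y,z$, the set $P(x,z)$ consists of an initial interval contained in $P(x,y)$, a middle interval of at most $D$ elements, and a terminal interval contained in $P(y,z)$.
\item\label{G3} We have $\#P(x,y)\leqslant D(1+d(x,y))$. The positions of two gates $p,p'$ in $P(x,y)$ differ by at most $D(1+d(p,p'))$.
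\item\label{G4} Given $g_0,\dots,g_j\in G$, there are $f_i,f_i'\in F$ such that for
$w:=g_0f_1f_1'g_1\cdots f_jf_j'g_j$
the prefixes $p_i:=g_0f_1f_1'\cdots g_{i-1}f_i$, for $1\leqslant i\leqslant j$, form a strictly increasing sequence in $P(1,w)$.
\item\label{G5} There are maps $g\mapsto g^+\in gF$ and $v\mapsto b(v)\in\mathbb Z$ on $G$ such that $g^+\in P(1,g^+hc^bv)$ for all $g,v\in G$ and all integers $b\neq b(v)$.
\item\label{G6} In case \textup{(C)}, if $p\in P(x,y)$ then $p.o$ is within $D$ of every geodesic from $x.o$ to $y.o$.
\end{enumerate}
\end{proposition}

\begin{proof}
Define $P(x,y):=\{p\in G\mid pE,\,phE\in\YY[xE,yE]\}$. Order it by the position of $pE$, breaking ties arbitrarily. Then \ref{G1} is clear. By \ref{P3}, the elements between $pE$ and $phE$ belong to $p\YY[E,hE]$, so the positions of $pE$ and $phE$ differ by at most $\#\YY[E,hE]$. The pair $(pE,phE)$ determines $p$ up to the finite group $E\cap hEh^{-1}$. Hence, each element of $\YY[xE,yE]$ equals $pE$ for boundedly many $p\in P(x,y)$.

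For \ref{G2}, put $\X:=xE$, $\W:=yE$, and $\Z:=zE$, and let $\Y_1$ be an interior element of $\YY[\X,\Z]$. We claim that either all predecessors of $\Y_1$ lie in $\YY[\X,\W]$, or all its successors lie in $\YY[\W,\Z]$. If $\W=\Y_1$ this is \ref{P3}. Otherwise, by the triangle inequality and symmetry, we may suppose $d_{\Y_1}(\X,\W)>\theta$. Let $\X\order\Y_0\order\Y_1$. Then $d_{\Y_0}(\X,\Y_1)>2\theta$, so \ref{P1} gives $d_{\Y_1}(\Y_0,\W)=d_{\Y_1}(\X,\W)>\theta$. Thus $\W\neq\Y_0$, and \ref{P1} gives $d_{\Y_0}(\X,\W)=d_{\Y_0}(\X,\Y_1)>2\theta$. This proves the claim. Applying it to the successor of the first element not in $\YY[\X,\W]$ gives the analogue of \ref{G2} for $\YY[\X,\Z]$, with a middle interval of at most two elements. By the first paragraph, \ref{G2} follows.

For \ref{G6}, suppose $pE\order phE$, the other case being symmetric. By \ref{P1}--\ref{P3}, $d_{pE}(phE,yE)\leqslant\theta$. So the projection of $y.o$ to $pE.o$ is boundedly close to that of $phE.o$, and hence to $p.o$. A geodesic from $x.o$ to $y.o$ meets the closed $C'$--neighborhood of $pE.o$, either because $pE=xE$ or by the choice of $\theta$. Its last point in that neighborhood is boundedly close to the projection of $y.o$.

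The first part of \ref{G3} follows from \ref{G6} and properness in case (C). In case (A) it follows by applying \ref{G2} along the chain of $x^{-1}y$, since $\CC$ is finite. For the second part, \ref{P3} and the first paragraph show that all but boundedly many of the gates between $p$ and $p'$ in $P(x,y)$ belong to $P(p,p')$.

For the remaining properties, consider $\Z_0,\dots,\Z_m\in\YY$ with consecutive terms distinct and $d_{\Z_i}(\Z_{i-1},\Z_{i+1})>2\theta$ for $0<i<m$. Induction on $b-a$, using \ref{P1} and \ref{P2}, shows that $d_{\Z_i}(\Z_a,\Z_b)=d_{\Z_i}(\Z_{i-1},\Z_{i+1})$ and $\Z_a\neq\Z_b$ whenever $a<i<b$. So the $\Z_i$ lie in $\YY[\Z_0,\Z_m]$ in increasing order.

Let $F$ consist of the products $h^ac^{a'}h^{a''}$ with exponents in $\{0,1\}$. In \ref{G4}, first replace each $g_i\in E$ by $g_ih$, or by $hg_i$ if $i=j$. These extra letters are absorbed into the adjacent element of $F$ at the end. Now no $g_i$ lies in $E$. Take $f_i=c^{a_i}$ and $f_i'=hc^{b_i}$. The previous paragraph applies to
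$E,\,p_1E,\,p_1hE,\,\dots,\,p_jE,\,p_jhE,\,wE$
provided that for all $i$:
\[d_E(c^{-a_i}g_{i-1}^{-1}E,hE)>2\theta\quad\text{and}\quad d_E(h^{-1}E,c^{b_i}g_iE)>2\theta.\]
By \eqref{eq:spin}, the first condition fails for at most one integer $a_i$, which depends only on $g_{i-1}$. The second fails for at most one integer $b_i$, which depends only on $g_i$. This proves \ref{G4}, and also \ref{G5} for $v\notin E$. If $v\in E$ then $g^+hc^bvE=g^+hE$, and the second condition is not needed.
\end{proof}

Put $\ell(g):=\#P(1,g)$. Then $\ell(g^{-1})=\ell(g)$ and $\ell(gg')\leqslant\ell(g)+\ell(g')+D$.

\section{Finding a prescribed element of $N$ along a geodesic}

The strict inequality comes from the following estimate.

\begin{proposition}\label{key}
Let $\Omega$ be a $G$--set whose point stabilizers lie in $N$. If $N$ preserves no mean on $\Omega$ then $(s-\delta)\|K_s\|_\Omega\to0$ as $s$ decreases to $\delta$.
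\end{proposition}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose $N$ preserves no mean on $\Omega:=\bigsqcup_{H\in\mathcal H}G/H$. Take $s>\delta$ close to $\delta$, and put $\beta:=2(s-\delta)$. By Proposition~\ref{key} we can arrange $C_0\beta\|K_s\|_\Omega<1$. Then Lemma~\ref{resolvent} gives $\|K_{s-\beta}\|_\Omega<\infty$. By \eqref{eq:norms}, every $H\in\mathcal H$ has $\delta_H\leqslant s-\beta<\delta$. The converse is Proposition~\ref{mean} below.
\end{proof}

For $\Omega=G$ this shows $K_{s-\beta}\in\ell^2(G)$, so $\delta_G/2\leqslant s-\beta<\delta_N$, as claimed in the introduction.

\begin{proof}[Proof of Corollaries~\ref{cor:normal} and~\ref{cor:teich}]
In Corollary~\ref{cor:normal} we may assume $N$ is infinite. Since $N/N'$ acts freely on $G/N'$, it preserves a mean if and only if it is amenable. Examples (1)--(3) and uniform lattices satisfy (A), see \cite[Section~8]{Osi}. For a non-uniform lattice and large $R$, the set $\mathcal O_R$ lies in finitely many two-sided translates of cusp subgroups. So the complementary growth is at most $(n-1)/2$, which is less than $\delta_N$ by \cite{AC}. Thus (C) holds.

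The action on Teichm\"uller space satisfies (C) with $N=G$ by \cite{ACT}, and $\delta_G=6g-6$ by \cite{ABEM}. The squares of the twists about two curves that meet once generate a free group of rank two without pseudo-Anosov elements. It acts freely on $G/H$ for every $H$ as in the last statement, so the disjoint union of these sets has no $G$--invariant mean.
\end{proof}

The rest of this section proves Proposition~\ref{key}. Lemmas~\ref{apriori} and~\ref{omit} are upper bounds obtained by joining elements with connectors from $N$. Lemmas~\ref{morse} and~\ref{slow} are needed only in case (A), where they show that long elements with few gates are exponentially rare. Lemma~\ref{efficient} turns an occurrence of $t$ into a nearly geodesic factorization. We then count such factorizations.

\begin{lemma}\label{apriori}
There is $C_1$ such that for all $\alpha\in(0,1]$ and $s\in(\delta,\delta+1]$:
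\[\|\exp(-\alpha\ell)K_\delta\|\leqslant C_1/\alpha\quad\text{and}\quad\|K_s\|\leqslant C_1/(s-\delta).\]
\end{lemma}
\begin{proof}
Let $J:=\exp(-\alpha\ell)K_s$. Send $(g_0,\dots,g_j)$ to the element $w$ of \ref{G4}. Since $F\subset N$, we have $w\in N$ whenever $g_0\cdots g_j\in N$. Subadditivity of $|\cdot|$ and $\ell$ gives $\prod_iJ(g_i)\leqslant C^jJ(w)$, with $C$ independent of $\alpha$ and $s$. The tuple is determined by $w$, the connectors $f_i,f_i'$, and the subset $\{p_1,\dots,p_j\}$ of the ordered set $P(1,w)$. So the number of preimages of $w$ is at most
$64^j\binom{\ell(w)}{j}\leqslant(64/\alpha)^j\exp(\alpha\ell(w))$.
Hence:
\[J^{*(j+1)}(N)\leqslant(64C/\alpha)^jK_s(N).\]
As $K_s(N)<\infty$, \eqref{eq:kesten} gives $\|J\|\leqslant64C/\alpha$. Letting $s$ decrease to $\delta$ proves the first bound. For the second, take $\alpha:=(s-\delta)/D$, so that $K_s\leqslant3\exp(-\alpha\ell)K_\delta$ by \ref{G3}.
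\end{proof}

Let $L\geqslant1$ be an integer and let $t\in N$. Call $p\in G$ \emph{marked} for $(x,y)$ if at least $L$ elements of $P(x,y)$ lie within $2DL$ of $p$. Call $p$ an \emph{occurrence of $t$} for $(x,y)$ if both $p$ and $pt$ are marked. Let $A_t$ be the set of $g\in G$ such that there is no occurrence of $t$ for $(1,g)$. By \ref{G1}, it is closed under inversion.

\begin{lemma}\label{omit}
There is $C_2>0$, independent of $t$ and $L$, such that:
\[\|\one_{A_t}K_\delta\|\leqslant(1+|t|)\exp(C_2L+\delta|t|).\]
\end{lemma}
\begin{proof}
Let $Z(x,y)$ be the set of gates in $P(x,y)$ that are within $2DL$ of an occurrence of $t$ for $(x,y)$. Put $M:=D(1+|t|+4DL)$. If $q\in Z(x,z)$, then the gates witnessing this lie within $|t|+4DL$ of $q$, so by \ref{G3} their positions differ from that of $q$ by at most $M$. Unless $q$ is within $M$ positions of the middle interval in \ref{G2}, it follows that $q\in Z(x,y)\cup Z(y,z)$. Therefore:
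\begin{equation}\label{eq:Z}
\#Z(x,z)\leqslant\#Z(x,y)+\#Z(y,z)+3M.
\end{equation}

Given $g_0,\dots,g_j\in A_t$, insert the sequence $1,\dots,1,t,1,\dots,1$ between each pair of consecutive terms, with $L-1$ ones on each side of $t$. Apply \ref{G4} to the result. We obtain
\[w=g_0\tau_1g_1\cdots\tau_jg_j,\quad\text{with }\tau_i\in F^{2L}\,t\,F^{2L}\subset N\text{ and }|\tau_i|\leqslant|t|+4DL.\]
Each $\tau_i$ supplies $L$ gates on each side of its letter $t$, and hence an occurrence of $t$ for $(1,w)$. So the first gate $z_i$ that it supplies lies in $Z(1,w)$.

On the other hand, $Z(1,g_i)=\emptyset$ and $\#Z(1,\tau_i)\leqslant\ell(\tau_i)\leqslant M$, so $\#Z(1,w)\leqslant7Mj$ by \eqref{eq:Z}. The tuple is determined by $w$, the $4Lj$ connectors, and the subset $\{z_1,\dots,z_j\}\subset Z(1,w)$. Thus $w$ has at most $8^{4Lj}(7Mj)^j/j!\leqslant(21M\cdot8^{4L})^j$ preimages. For $s>\delta$ we get:
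\[(\one_{A_t}K_s)^{*(j+1)}(N)\leqslant\Big(21M\cdot8^{4L}\exp\big(s(|t|+4DL)\big)\Big)^jK_s(N).\]
Apply \eqref{eq:kesten} and let $s$ decrease to $\delta$.
\end{proof}

It is essential that the coefficient of $|t|$ in the exponent is exactly $\delta$.

The next two lemmas give a counterpart, for the norm $\|\cdot\|$, of the genericity results of Choi \cite{Cho} and of Ding and Yang \cite{DY2}.

\begin{lemma}\label{morse}
Assume \textup{(A)}. For each $\epsilon>0$ there are $R_\epsilon$ and $C_\epsilon$ such that for every $w\in G$:
\begin{enumerate}
\item For $a\leqslant b$, at most $\epsilon(b-a)$ elements of $P(w_a,w_b)$ are farther than $R_\epsilon$ from $\{w_a,\dots,w_b\}$.
\item If $w=v_1\cdots v_j$ is obtained by cutting the chain of $w$, then $\sum_i\ell(v_i)\leqslant\ell(w)+2\epsilon|w|+C_\epsilon j$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), cut the subchain after every $\lceil D/\epsilon\rceil$ steps. By \ref{G2}, all but $\epsilon(b-a)$ of its gates are gates of one of the pieces. Up to translation there are finitely many possible pieces, each with finitely many gates.

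For (2), discard pieces with no steps. Let $1=x_0,\dots,x_j=w$ be the cutting vertices, and let $P_i:=P(x_{i-1},x_i)$. We count pairs $(i,p)$ with $p\in P_i$. Call such a pair \emph{near} if $p$ is within $R_\epsilon$ of the $i$th subchain, and \emph{far} otherwise. By (1) there are at most $\epsilon n(w)$ far pairs.

The chain follows a geodesic. So a point belonging to two near pairs is boundedly close to some $x_i$, and any point belongs to boundedly many near pairs. By properness, such points account for at most $Cj$ near pairs, with $C$ depending on $\epsilon$. The remaining near pairs have distinct points. At most $\epsilon n(w)$ of these points also belong to a far pair, and each of the others lies in exactly one $P_i$.

By \ref{G1} and \ref{G2}, for each $k$ at most $3D$ points lie in exactly one of $P(1,x_{k-1})$, $P_k$, and $P(1,x_k)$. Suppose $p$ is not among these $3Dj$ points, and lies in $P_i$ and in no other $P_k$. By induction on $k$, we have $p\in P(1,x_k)$ exactly when $k\geqslant i$. In particular $p\in P(1,w)$. Since $n(w)\leqslant|w|+1$, this proves (2).
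\end{proof}

\begin{lemma}\label{slow}
Assume \textup{(A)}. There are $\alpha,\eta>0$ such that $\|\exp(\eta|\cdot|-\alpha\ell)K_\delta\|<\infty$.
\end{lemma}
\begin{proof}
Choose $\epsilon>0$ with $3\epsilon\exp(2)C_0C_1<1$. Then choose $\alpha\in(0,1]$ with $\alpha C_\epsilon\leqslant1$ and $\beta:=3\alpha\epsilon\leqslant\beta_0$. Let $J:=\exp(-\alpha\ell)K_\delta$. For each factorization $w=g_0u_{i_1}g_1\cdots u_{i_j}g_j$ in the proof of Lemma~\ref{resolvent}, Lemma~\ref{morse} gives:
\[\exp(-\alpha\ell(w)-2\alpha\epsilon|w|)\leqslant\exp(2j+1)\prod_{k=0}^j\exp(-\alpha\ell(g_k)).\]
Inserting this into that proof, with $s=\delta$, yields:
\[\exp(\alpha\epsilon|\cdot|)J\leqslant\sum_{j\geqslant0}\exp(2j+1)\,J*(W_\beta*J)^{*j}.\]
By Lemma~\ref{apriori}, $\|W_\beta\|\|J\|\leqslant3\epsilon C_0C_1$, so the right side has finite norm. Take $\eta:=\alpha\epsilon$.
\end{proof}

\begin{lemma}\label{efficient}
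There is $C_3$ such that for every $\Lambda'\geqslant1$ the following holds for all sufficiently large $L$. Let
$V:=\{v\in G\mid\ell(v)\leqslant C_3L\text{ and }|v|\geqslant\Lambda'L\}$
in case \textup{(A)}, and $V:=\emptyset$ in case \textup{(C)}. Let $t\in N$, $w\in G$, and $i<i'$, and suppose $v:=w_i^{-1}w_{i'}\notin A_t$. Then at least one of the following is true.
\begin{enumerate}
\item $v=gt^{\pm1}g'$ for some $g,g'$ with $|g|+|t|+|g'|\leqslant|v|+13DL$.
\item $w_a^{-1}w_b\in V$ for some $i\leqslant a<b\leqslant i'$.
\end{enumerate}
\end{lemma}
\begin{proof}
There is $p$ such that $p$ and $pt$ are marked for $(w_i,w_{i'})$. In case (C), \ref{G6} shows that $p.o$ and $pt.o$ are within $3DL$ of one geodesic from $w_i.o$ to $w_{i'}.o$. Visiting them in the order in which they appear gives (1).

In case (A), suppose (2) fails. We show that every marked point $q$ is within $3DL$ of $\{w_i,\dots,w_{i'}\}$. Then the same argument gives (1) once $DL\geqslant8R$.

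Let $\Sigma$ be a set of $L$ gates within $2DL$ of $q$. Choose a minimal interval $[a,b]\subset[i,i']$ with $\Sigma\subset P(w_a,w_b)$. By \ref{G2}, all elements of $P(w_a,w_b)$ after the first $D+\max_\CC\ell$ lie in $P(w_{a+1},w_b)$. By minimality, $\Sigma$ contains one of these first elements. Likewise, it contains one of the last $D+\max_\CC\ell$ elements. Since $\Sigma$ has diameter at most $4DL$, \ref{G3} gives $\ell(w_a^{-1}w_b)\leqslant C_3L$, for a constant $C_3$ independent of $L$ and $\Lambda'$.

As (2) fails, $d(w_a,w_b)<\Lambda'L$, so $b-a\leqslant2\Lambda'L$ for large $L$. Apply Lemma~\ref{morse}(1) with $\epsilon:=1/(4\Lambda')$. Some element of $\Sigma$ is within $R_\epsilon$ of the subchain, and $R_\epsilon\leqslant DL$ for large $L$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{key}]
We choose the parameters in order. Put $C_4:=C_2+1+14(\delta+1)D$. Since $N$ preserves no mean on $\Omega$, by passing to a convolution power we find a finitely supported symmetric probability measure $\nu_0$ on $N$ with $\|\nu_0\|_\Omega\leqslant\exp(-C_4-1)$. Let $\Lambda$ bound the norms of the elements of its support. By Lemma~\ref{slow} we can choose $\Lambda'$ such that for all $L$:
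\begin{equation}\label{eq:V}
\|\one_VK_\delta\|\leqslant C\exp\big(-(C_2+2+\delta\Lambda)L\big).
\end{equation}
Finally, let $L$ be large and put $\nu:=\nu_0^{*L}$. In what follows $s\in(\delta,\delta+1]$, and $C$ does not depend on $s$, $L$, or $t$.

Fix $t$ in the support of $\nu$, so $|t|\leqslant\Lambda L$. Let $m=m_t:=\lceil\exp((C_2+1)L+\delta|t|)\rceil$. A \emph{window} of $w$ is a pair $0\leqslant i<i'\leqslant n(w)$ with $i'-i\leqslant m$. There are at least $m(n(w)-m)$ windows. Define:
\begin{itemize}
\item $n_1(w)$, the number of pairs $i<i'$ with $w_i^{-1}w_{i'}\in A_t$;
\item $n_2(w)$, the number of factorizations $w=gt^{\pm1}g'$ with $|g|+|t|+|g'|\leqslant|w|+14DL$;
\item $n_3(w)$, the number of pairs $a<b$ with $w_a^{-1}w_b\in V$.
\end{itemize}
A window satisfying Lemma~\ref{efficient}(1) gives a factorization counted by $n_2(w)$ in which $r_i-14DL\leqslant|g|\leqslant r_{i'}+14DL$. So a given factorization arises from at most $m(m+28DL+2)\leqslant2m^2$ windows. A pair counted by $n_3(w)$ lies in at most $m^2$ windows. Therefore:
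\begin{equation}\label{eq:count}
n(w)\leqslant m+\frac{n_1(w)}m+2m\,n_2(w)+m\,n_3(w).
\end{equation}

Cutting the chain at two vertices gives $n_1K_s\leqslant C\,K_s*(\one_{A_t}K_\delta)*K_s$, and similarly for $n_3$ and $V$. The definition of $n_2$ gives:
\[n_2K_s\leqslant\exp\big(14(\delta+1)DL-\delta|t|\big)\,K_s*(\one_t+\one_{t^{-1}})*K_s.\]
When we multiply by $m$, the factor $\exp(-\delta|t|)$ cancels. So \eqref{eq:count} gives $nK_s\leqslant m_tK_s+C\,K_s*\Psi_t*K_s$, where:
\[\Psi_t:=m_t^{-1}\one_{A_t}K_\delta+m_t\one_VK_\delta+\exp(C_4L)(\one_t+\one_{t^{-1}}).\]
Average this inequality over $t$ with respect to $\nu$. We bound the first two terms of $\Psi_t$ using \eqref{eq:norms}, Lemma~\ref{omit}, and \eqref{eq:V}. The third averages to $2\exp(C_4L)\nu$. Thus:
\[\Big\|\sum_t\nu(t)\Psi_t\Big\|_\Omega\leqslant C(1+\Lambda L)\exp(-L).\]
Put $\epsilon:=s-\delta$. Lemma~\ref{apriori} gives $\|K_s\|_\Omega\leqslant C_1/\epsilon$, so
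$\limsup_{\epsilon\to0}\epsilon^2\|nK_s\|_\Omega\leqslant C(1+\Lambda L)\exp(-L)$.
Since $L$ is arbitrarily large, $\epsilon^2\|nK_s\|_\Omega\to0$.

It remains to remove the factor $n$. For $B>0$ we have $|w|\leqslant Bn(w)+\sum_{|u_i|>B}|u_i|$. Hence
$|\cdot|K_s\leqslant BnK_s+C\,K_s*W^B*K_s$,
where $W^B$ is the restriction of $|\cdot|K_\delta$ to $\{u\in\CC\mid|u|>B\}$. By \eqref{eq:tail}, $W^B(G)\to0$ as $B\to\infty$. It follows that $\epsilon^2\big\||\cdot|K_s\big\|_\Omega\to0$.

Finally, let $\lambda>0$. Separating the cases $|w|\geqslant\lambda/\epsilon$ and $|w|<\lambda/\epsilon$ gives:
\[K_s\leqslant(\epsilon/\lambda)|\cdot|K_s+3K_{\delta+\epsilon/\lambda}.\]
By Lemma~\ref{apriori}, $\limsup_{\epsilon\to0}\epsilon\|K_s\|_\Omega\leqslant3C_1\lambda$. Let $\lambda$ tend to $0$.
\end{proof}

\section{Invariant means give full growth}

The idea of averaging logarithms against a mean is due to Roblin \cite{Rob}; see also \cite{Cou}. Since $H$ need not be normal, we cannot take connectors from $H$. We use \ref{G5} instead.

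\begin{proposition}\label{mean}
If $H\leqslant G$ and $N$ preserves a mean on $G/H$, then $\delta_H\geqslant\delta_N$.
\end{proposition}
\begin{proof}
Suppose instead that $\delta_H<s<s+2\eta<\delta_N$ for some $s$ and $\eta$. By inversion we get a mean $\mathfrak m$ on $H\backslash G$ that is invariant under the right action of $N$. For $y\in H\backslash G$ let:
\[\phi(y):=\sum_{v\in G,\ yv=H}\exp(-s|v|)<\infty,\qquad\psi_g(y):=\log\frac{\phi(yg)}{\phi(y)}.\]
Then $|\psi_g|\leqslant s|g|$ and $\psi_{gg'}(y)=\psi_g(y)+\psi_{g'}(yg)$. So $\chi(g):=\mathfrak m(\psi_g)$ defines a homomorphism $N\to\mathbb R$.

Choose $\epsilon>0$ with $2\epsilon s<(1-2\epsilon)\eta$. For $b\in\mathbb Z$, let $\Omega_b$ be the set of $y$ such that the terms with $b(v)=b$ contribute more than half of $\phi(y)$. These sets are disjoint, so we can fix $b$ with $\mathfrak m(\Omega_b)\leqslant\epsilon$. For $r\geqslant1$ put:
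\[A:=\{g^+hc^b\mid g\in N,\ |g|\leqslant r,\ \chi(g)\geqslant0\}\subset N.\]
Then $\#A\geqslant\frac1{16}\#\{g\in N\mid|g|\leqslant r\}$. Every $a\in A$ has $|a|\leqslant r+C$ and $\chi(a)\geqslant-C$, with $C$ independent of $r$.

If $w=g^+hc^bv$ and $b(v)\neq b$, then $g^+\in P(1,w)$ by \ref{G5}. By \ref{G3}, at most $Cr$ elements of $P(1,w)$ have norm at most $r+D$. So the map $(a,v)\mapsto av$ is at most $Cr$-to-one on pairs with $a\in A$ and $b(v)\neq b$. Hence, for every $y$:
\[\sum_{a\in A,\ ya\notin\Omega_b}\phi(ya)\leqslant Cr\exp(sr)\phi(y).\]
Thus at most $Cr\exp((s+\eta)r)$ elements $a\in A$ satisfy both $ya\notin\Omega_b$ and $\psi_a(y)>-\eta r$. There are arbitrarily large $r$ for which this number is less than $\epsilon\#A$.

For such $r$, weight the pairs $(a,y)$ by the uniform measure on $A$ and by $\mathfrak m$. By invariance, the pairs with $ya\in\Omega_b$ have weight at most $\epsilon$. So $\psi_a(y)\leqslant-\eta r$ outside a set of weight at most $2\epsilon$, and:
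\[-C\leqslant\frac1{\#A}\sum_{a\in A}\chi(a)\leqslant-(1-2\epsilon)\eta r+2\epsilon s(r+C).\]
This is false for large $r$.
\end{proof}

\section{The polynomial correction}

In this section we assume (C), and that $Q:=G/N$ is non-amenable. For $s\in(\delta,\delta+1]$ and $x,y\in Q$ put:
\[U(x,y):=\sum_{v\in G,\ xv=y}\exp(-s|v|),\qquad I_s:=\sum_{y\in Q}U(1,y)^2.\]
The kernel $U$ is symmetric and left invariant, and $U(xg,y)\geqslant\exp(-s|g|)U(x,y)$. Its operator norm is $\|K_s\|$, so $I_s$ is finite. Constants in this section do not depend on $s$.

\begin{proposition}\label{bubble}
$I_s\leqslant C(s-\delta)^{-1/2}$.
\end{proposition}

We bound $I_s^3$ by the sum of $U(1,a)U(a,b)U(b,1)$ over all $a,b\in Q$. For random walks on hyperbolic groups, such a comparison is made in \cite{Gou} using thin triangles. Here $Q$ has no geometry to use. We rely instead on a coarse maximum principle for $U$.

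For $v,z,w\in G$ let $\langle v,z,w\rangle:=d(v,z)+d(z,w)-d(v,w)\geqslant0$. Moving one argument a distance $r$ changes this by at most $2r$, and:
\begin{equation}\label{eq:four}
\langle v,g,z\rangle+\langle v,z,w\rangle=\langle g,z,w\rangle+\langle v,g,w\rangle.
\end{equation}
Fix a large constant $\Delta$. Say that $g$ \emph{cuts} $(v,w)$ if $\min\{\langle v,g,z\rangle,\langle z,g,w\rangle\}\leqslant\Delta$ for every $z\in G$. Taking $z=w$ shows that then $\langle v,g,w\rangle\leqslant\Delta$.

Given $g,v\in G$, apply \ref{G4} to $g,1,\dots,1,v$, with $D$ ones, and call the result $g\star v$. Thus $g\star v=gfv$ with $f$ in a fixed finite subset of $N$, and $P(1,g\star v)$ has $D+1$ elements boundedly close to $g$. For any $z$, \ref{G2} puts one of them in $P(1,z)\cup P(z,g\star v)$. So by \ref{G6} we can choose $\Delta$ such that $|f|\leqslant\Delta$ and $g$ cuts $(1,g\star v)$, for all $g$ and $v$. In particular, $|g\star v|$ differs from $|g|+|v|$ by at most $2\Delta$.

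\begin{lemma}\label{cut}
Suppose $g$ cuts $(v,w)$, $\langle v,z,w\rangle\leqslant B$, and $d(v,z)\geqslant d(v,g)$. Then $\langle v,g,z\rangle\leqslant\Delta+B$ and $\langle g,z,w\rangle\leqslant\Delta+2B$.
\end{lemma}
\begin{proof}
If $\langle v,g,z\rangle>\Delta$ then $\langle z,g,w\rangle\leqslant\Delta$. In that case \eqref{eq:four}, with $g$ and $z$ exchanged, gives $\langle v,z,g\rangle\leqslant\Delta+B$. The last hypothesis gives $\langle v,g,z\rangle\leqslant\langle v,z,g\rangle$. This proves the first bound, and the second follows from \eqref{eq:four}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{second}, assuming Proposition~\ref{bubble}]
Let $\sigma_i$ be the restriction of $K_\delta$ to the shell $\{g\mid i\leqslant|g|<i+1\}$. By Lemma~\ref{cut}, two elements of one shell that cut $(1,w)$ are within $2\Delta+1$ of each other. So $\star$ is bounded-to-one when its first argument is restricted to a shell. This has two consequences.

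First, $(\sigma_i*K_s)(x)\leqslant C\exp((s-\delta)i)K_s(x)$ for every coset $x\in Q$. By the Schur test, letting $s$ decrease to $\delta$, we get $\|\sigma_i\|\leqslant C$.

Second, let $\xi_i$ be the norm of the image of $\sigma_i$ in $\ell^2(Q)$. Then:
\[\xi_i^2=(\sigma_i*\sigma_i)(N)\leqslant C\sum_{|k-2i|\leqslant2\Delta+2}\sigma_k(N).\]
Cutting out one step of the chain, and using \eqref{eq:tail} and the Cauchy--Schwarz inequality, gives:
\[\sum_{w\in N}|w|K_s(w)\leqslant C\sum_{u\in\CC}|u|K_\delta(u)\,(K_s*\one_u*K_s)(N)\leqslant CI_s.\]
Taking $s=\delta+1/r$ in Proposition~\ref{bubble}, we get $\sum_{i\leqslant r}(i+1)\xi_i^2\leqslant Cr^{1/2}$. The Cauchy--Schwarz inequality on dyadic intervals then gives $\sum_{i\leqslant r}\xi_i\leqslant Cr^{1/4}$.

Now let $r\geqslant1$ be an integer, and let $w\in N$ lie in the $r$th shell. Its steps satisfy $r^2\leqslant2\sum_{a\leqslant b}|u_a||u_b|$. Each pair $a\leqslant b$ gives a factorization $w=g_1ug_2u'g_3$ with $u=u_a$ and $u'=u_b$, except that $g_2=u'=1$ if $a=b$. Each factorization arises at most twice, and its total norm is between $r$ and $r+1+8R$. So, given $u$, $u'$, and the shells of $g_1$ and $g_3$, there are boundedly many possible shells for $g_2$. Moreover,
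$(\sigma_i*\one_u*\sigma_k*\one_{u'}*\sigma_j)(N)\leqslant\xi_i\|\sigma_k\|\xi_j$.
Hence:
\[r^2\sigma_r(N)\leqslant C\Big(\sum_{u\in\CC}(1+|u|)^2K_\delta(u)\Big)^2\Big(\sum_{i\leqslant r+1+8R}\xi_i\Big)^2\leqslant Cr^{1/2}.\]
Since $\delta>0$, summing over shells proves the theorem.
\end{proof}

For $S\subset Q$, let $U^S(x,y)$ be the part of the sum defining $U(x,y)$ coming from those $v$ for which there is $p\in G$ with $xp\in S$ and $\langle1,p,v\rangle\leqslant13\Delta$. Informally, it counts the paths from $x$ to $y$ that visit $S$. The next lemma gives a maximum principle and a last exit inequality. The first part is a Vitali argument for shadows, of the kind used in \cite{Rob,Cou}.

\begin{lemma}\label{potential}
There are a constant $M$ and, for each $t\in G$, a constant $C_t$, such that for all $S\subset Q$ and $a,b\in Q$:
\begin{enumerate}
\item If $U(\cdot,b)\leqslant\lambda U(\cdot,a)$ on $S$, then $U^S(\cdot,b)\leqslant M\lambda U(\cdot,a)$ on $Q$.
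\item $\sum_{x\in S}U(a,x)\big(U(xt,b)-U^S(xt,b)\big)\leqslant C_tU(a,b)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), fix $x\in Q$. List the elements $p\in G$ with $xp\in S$ in order of non-decreasing norm. Select $p$ if $p\star G$ is disjoint from the corresponding sets for the elements already selected. For every listed $p'$ there is a selected $p$ with $|p|\leqslant|p'|$ such that $p\star G$ meets $p'\star G$. Lemma~\ref{cut} gives $\langle1,p,p'\rangle\leqslant2\Delta$. So, by \eqref{eq:four}, $\langle1,p',v\rangle\leqslant13\Delta$ implies $\langle1,p,v\rangle\leqslant15\Delta$. Summing over selected $p$:
\[U^S(x,b)\leqslant C\sum_pK_s(p)U(xp,b)\leqslant C\lambda\sum_pK_s(p)U(xp,a)\leqslant M\lambda U(x,a).\]
The last step holds because $(p,v)\mapsto p\star v$ is bounded-to-one for selected $p$, and $p\star v\in pvN$.

The left side of (2) is the sum of $K_s(g)K_s(v)$ over pairs $(g,v)$ such that $ag\in S$, $agtv=b$, and $v$ does not contribute to $U^S(agt,b)$. Send such a pair to $w:=g\star(t\star v)=gftf'v$. Then $aw=b$ and $|w|\leqslant|g|+|v|+|t|+2\Delta$. It suffices to bound the number of preimages of $w$ in terms of $t$.

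Let $(g,v)$ be a preimage with $|g|$ minimal, and let $(g',v')$ be another. Lemma~\ref{cut} gives $\langle g,g',w\rangle\leqslant3\Delta$, so $\langle gf,g',w\rangle\leqslant5\Delta$. Also, $gft$ cuts $(gf,w)$. If $d(gf,g')\geqslant|t|$, then Lemma~\ref{cut} gives $\langle gft,g',w\rangle\leqslant11\Delta$, so $\langle gftf',g',w\rangle\leqslant13\Delta$. Then $p:=(gftf')^{-1}g'$ satisfies $\langle1,p,v\rangle\leqslant13\Delta$ and $agtp=ag'\in S$, contrary to the condition on $v$. Hence $d(g,g')\leqslant|t|+\Delta$. This leaves boundedly many choices for $g'$, and then for $v'$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{bubble}]
Since $Q$ is non-amenable, there is a finitely supported probability measure $\nu$ on $G$ with $\|\nu\|\leqslant(8M)^{-1/2}$. So, for each $s$, some $t$ in the support of $\nu$ satisfies
$\sum_aU(x,a)U(xt,a)\leqslant(8M)^{-1/2}I_s$.
The left side does not depend on $x$. As $t$ ranges over a finite set, constants may depend on it.

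Say that $(a,b)$ \emph{splits at} $x$ if $U(x,a)U(xt,b)\geqslant4M\,U(xt,a)U(x,b)$. The sum of $U(x,a)^2U(xt,b)^2$ over all pairs $(a,b)$ is $I_s^2$. The pairs that do not split contribute at most
$4M\big(\sum_aU(x,a)U(xt,a)\big)^2\leqslant I_s^2/2$.
Since $U(xt,b)\leqslant CU(x,b)$, for every $x$ we get:
\begin{equation}\label{eq:split}
\sum_{(a,b)\text{ splits at }x}U(x,a)^2U(x,b)^2\geqslant I_s^2/C.
\end{equation}

Fix $a,b\in Q$. For $\lambda>0$, let $S_\lambda$ be the set of $x$ at which $(a,b)$ splits and $\lambda/2<U(x,b)/U(x,a)\leqslant\lambda$. For $x\in S_\lambda$, Lemma~\ref{potential}(1) gives
$U^{S_\lambda}(xt,b)\leqslant M\lambda U(xt,a)\leqslant\frac12U(xt,b)$.
So Lemma~\ref{potential}(2) gives, for every $y\in Q$:
\begin{equation}\label{eq:band}
\sum_{x\in S_\lambda}U(y,x)U(x,b)\leqslant CU(y,b).
\end{equation}
By \eqref{eq:split}, at each $x$ some pair splits. Taking $y=x$ in \eqref{eq:band} for that pair shows $U(x,x)\leqslant C$. Now apply Lemma~\ref{potential}(1) to $S=\{x\}$ and the functions $U(\cdot,x)$ and $U(\cdot,1)$. Since $U^{\{x\}}(y,x)=U(y,x)$, for all $x,y\in Q$ we get:
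\begin{equation}\label{eq:triangle}
U(y,x)U(x,1)\leqslant CU(y,1).
\end{equation}

Let $j\in\mathbb Z$, $\lambda:=2^jU(b,1)/U(a,1)$, and $x\in S_\lambda$. Using \eqref{eq:triangle} with $y=a$ and with $y=b$:
\[U(x,a)U(x,b)U(x,1)^2\leqslant C\min\{\lambda U(a,1)^2,\lambda^{-1}U(b,1)^2\}=C2^{-|j|}U(a,1)U(b,1).\]
Multiply by $U(x,a)U(x,b)$, sum over $x\in S_\lambda$ using \eqref{eq:band} with $y=a$, and then sum over $j$:
\[\sum_{x\,:\,(a,b)\text{ splits at }x}U(x,a)^2U(x,b)^2U(x,1)^2\leqslant C\,U(1,a)U(a,b)U(b,1).\]
Finally, sum over $a$ and $b$. By \eqref{eq:split} the left side is at least $I_s^3/C$, while the right side is at most $C\|K_s\|I_s$. So $I_s^2\leqslant C\|K_s\|\leqslant C/(s-\delta)$, by Lemma~\ref{apriori}.
\end{proof}

\section{Questions}

For Teichm\"uller space, The\-o\-rem~\ref{main} covers only those normal subgroups $N$ whose growth rate exceeds the complementary growth.

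\begin{question}
Does the conclusion of Theorem~\ref{main} hold for every infinite normal subgroup of the mapping class group, with respect to the Teichm\"uller metric?
\end{question}

The proof of Theorem~\ref{second} uses strong contraction to obtain Lemma~\ref{potential}, and non-amenability to find pairs that split.

\begin{question}
Does Theorem~\ref{second} hold under hypothesis \textup{(A)}? Does it hold for amenable quotients that are not virtually abelian?
\end{question}

Our gap comes from inserting long elements of $N$, so it is presumably far from optimal. Grigorchuk's formula suggests a linear estimate.

\begin{question}
Assume \textup{(A)}, and let $\nu$ be a finitely supported symmetric probability measure whose support generates $G$. Is $\delta_G-\delta_H$ comparable to $1-\|\nu\|_{G/H}$, uniformly over subgroups $H$?
\end{question}

\end{document}
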